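\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ds}{d_{\star}}

\title{A Space-Optimal Fault-Tolerant $k$-Connectivity Oracle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an oracle that reports how many vertex-disjoint paths survive between two vertices of an undirected graph after a batch of failures. Let the graph have $n$ vertices and $m$ edges, let $\ds$ bound the number of failed vertices and edges, let $k$ be the largest connectivity of interest, and put $K=\ds+k$. The oracle occupies $O(\min\{m,Kn\})$ words, which matches the known lower bounds up to the word length. It answers every query exactly in $K^{O(1)}$ time, independently of $n$, and it is built by a Monte Carlo algorithm in time polynomial in $n$ and $K$. To our knowledge, near-linear space together with a polynomial dependence on $K$ was previously available only for $k=1$ and for $\ds=0$. The result follows from a more general data structure of linear size which, given any set $T$ of terminals, returns in $(K+|T|)^{O(1)}$ time a graph that preserves the minimum vertex cuts of size at most $K$ among them.
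\end{abstract}

\section{Introduction}

\subsection{Problem definition}

Let $G$ be a simple connected undirected graph with $n$ vertices and $m$ edges. We write $\kappa_G(x,y)$ for the maximum number of internally vertex-disjoint paths between $x$ and $y$. Given integers $\ds\geq 0$ and $k\geq 1$, we want a small data structure for the following queries:

\begin{quote}
\emph{``Given a set $F$ of at most $\ds$ failed vertices and edges, and two distinct vertices $x,y\notin F$, what is $\min\{k,\kappa_{G\setminus F}(x,y)\}$?''}
\end{quote}

Two special cases have been studied extensively. For $k=1$ this is the problem of connectivity under vertex failures \cite{DP20,LS22,PSSTV22,Kos23,LW24,LLPSW26,BFSW26}. Our starting point is the oracle of Kosinas~\cite{Kos25}, which solves it with $O(n)$ space and $O(1)$ query time for $\ds=3$. For $\ds=0$ it is the problem of $k$-connectivity oracles \cite{Nut22,PSY22}. The general query asks how far a damaged network is from separating $x$ and $y$, that is, how many further failures it can absorb.

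The general query is harder than its special cases for two reasons. When $k=1$, the separator to be tested is handed to the oracle, whereas for $k\geq2$ up to $k-1$ of its elements have to be found. When $\ds=0$, it suffices to remember one minimum cut for each pair, whereas after failures a cut that was far from minimum may become the relevant one.

Throughout, we work on a word RAM with $\Theta(\log n)$-bit words, and we measure space in words.

\subsection{Our contribution}

We solve the general problem in optimal space, with a query time that is polynomial in both parameters and does not depend on the graph.

\begin{theorem}\label{thm:main}
Let $K=\ds+k$. In time polynomial in $n$ and $K$ we can build a data structure of size $O(\min\{m,Kn\})$ which, given a set $F$ of at most $\ds$ vertices and edges and two vertices $x,y\notin F$, returns $\min\{k,\kappa_{G\setminus F}(x,y)\}$ in $K^{O(1)}$ time. If this value is less than $k$, a minimum set of vertices and edges that separates $x$ and $y$ in $G\setminus F$ can be reported in $K^{O(1)}\log n$ time.
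\end{theorem}

In all our results, only the construction is randomized. With probability at least $1-2^{-n}$ it produces a structure that is correct on \emph{all} queries. The construction can also be carried out deterministically in $2^{O(K)}n^{O(1)}$ time for Theorems~\ref{thm:main} and~\ref{thm:summary}.

The space is optimal up to the word length: $\Omega(\min\{m,\ds n\})$ bits are necessary already for $k=1$ \cite{DP20}, and $\Omega(kn)$ bits are necessary, in the worst case, already for $\ds=0$ \cite{PSY22}. For any fixed $\ds$ and $k$, we obtain $O(n)$ space and $O(1)$ query time.

Theorem~\ref{thm:main} follows from a stronger statement. A \emph{$K$-summary} of $G$ for a vertex set $T$ is a graph that has the same minimum vertex cuts among $T$ as $G$, up to size $K$, even if some vertices of $T$ are deleted (see Definition~\ref{def:summary}).

\begin{theorem}\label{thm:summary}
For every $K\geq2$, in time polynomial in $n$ and $K$ we can build a data structure of size $O(n+m)$ which, given a nonempty vertex set $T$, returns a $K$-summary of $G$ for $T$ in $(K+|T|)^{O(1)}$ time. The vertices outside $T$ are returned anonymously. Their identities can be included at the cost of an $O(\log n)$ factor in the time.
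\end{theorem}

Since the space in Theorem~\ref{thm:summary} does not grow with $K$, the parameters need not be known in advance.

\begin{corollary}\label{cor:all}
In polynomial time we can build a data structure of size $O(m\log n)$ which, given any set $F$ of vertices and edges and $x,y\notin F$, returns $\kappa=\kappa_{G\setminus F}(x,y)$ in $(2+|F|+\kappa)^{O(1)}$ time.
\end{corollary}

\begin{corollary}\label{cor:variants}
The following queries can also be answered in $K^{O(1)}$ time.
\begin{enumerate}[label=(\arabic*),nosep]
\item The query of Theorem~\ref{thm:main}, where the batch also inserts up to $\ds$ new edges.
\item The same query for edge-disjoint paths, with $O(k)$ times more space.
\item If $F$ consists of edges, the vertex connectivity of the whole graph $G\setminus F$, capped at $k$. With the space of (2), the same holds for its edge connectivity.
\end{enumerate}
\end{corollary}

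The proof rests on three observations.
\begin{enumerate}[label=(\arabic*)]
\item It suffices to decompose $G$ into bags in which every $K$ vertices leave at most one large \emph{connected component}. This is weaker than the usual notion of unbreakability, and it can be achieved in polynomial time.
\item A vertex of a bag may lie in exponentially many small cuts, and we never enumerate them. One local flow computation, in which every vertex is a very weak sink, finds a small set that contains the small side of an optimal cut for every way of partitioning the terminals.
\item The precomputed information for a subtree takes $K^{O(1)}$ words, but it is enough to store it for a $K^{-\Omega(1)}$ fraction of the subtrees and to reconstruct the rest on demand.
\end{enumerate}

We should also say what is not achieved. The exponent in $K^{O(1)}$ is large, and we have not tried to reduce it. The construction takes polynomial rather than near-linear time. In these two respects the specialized oracles for $k=1$ and for $\ds=0$ remain better.

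\subsection{Previous work}

Table~\ref{tab} lists the closest results. For $k=1$, the oracles of \cite{DP20,LS22,Kos23,LW24,BFSW26} are polynomial in $\ds$, but their update times depend on $n$. Pilipczuk et al.~\cite{PSSTV22} removed this dependence by means of unbreakable tree decompositions. Li et al.~\cite{LLPSW26} made that approach polynomial in $\ds$ at query time, with almost linear space and a preprocessing time exponential in $\ds$. Our oracle has the same overall shape as these two: it keeps the bags that are relevant to the query, and it replaces the rest of the decomposition by precomputed information. In their setting this information is a connectivity pattern, and a bag is handled by a bounded graph search. Neither suffices when part of the separator is unknown.

\begin{table}[h]
\centering\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|c|c|c|c|}
\hline
 & Range & Preprocessing & Space & Update + query\\ \hline\hline
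\cite{Kos25} & $k=1$, $\ds\leq3$ & $O(n+m)$ & $O(n)$ & $O(1)$\\ \hline
\cite{BFSW26} & $k=1$ & $O(\ds m\log^3n)$ & $O(m\log^3 n)$ & $\widetilde O(\ds^2)$\\ \hline
\cite{PSSTV22} & $k=1$ & $2^{2^{O(\ds)}}mn^2$ & $2^{2^{O(\ds)}}m$ & $2^{2^{O(\ds)}}$\\ \hline
\cite{LLPSW26} & $k=1$ & $\ds^{O(\ds^2)}n+\widetilde O(m+\ds^6n)$ & $O(\ds^2n\,\alpha_c(n))$ & $O(\ds^4)$\\ \hline
\cite{PSY22} & $\ds=0$ & $k^{O(1)}m^{1+o(1)}$ & $\widetilde O(kn)$ & $O(\log n)$\\ \hline
\textbf{This paper} & all $k$, $\ds$ & $(Kn)^{O(1)}$ & $O(\min\{m,Kn\})$ & $K^{O(1)}$\\ \hline
\end{tabular}
\caption{Oracles for connectivity under failures. Here $K=\ds+k$, $\widetilde O$ hides polylogarithmic factors, and $\alpha_c$ is a function of the inverse Ackermann hierarchy.}\label{tab}
\end{table}

For $k\geq2$ with failures, two general methods are available. Algebraic methods \cite{CLL13,BS19} can be polynomial in the parameters, but they store a matrix inverse of at least quadratic size. Hierarchies of vertex sparsifiers, as in the dynamic edge-connectivity algorithm of Jin and Sun~\cite{JS21}, use little space, but they depend exponentially on the connectivity. We know of no earlier oracle for the general query that has subquadratic space and a query time polynomial in $K$ and $\log n$.

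\subsection{Related work}

\paragraph{Vertex sparsifiers.}
Graphs that preserve the small cuts among a \emph{fixed} set of terminals were studied in \cite{CDK21,Liu23,SY22}. In Theorem~\ref{thm:summary} the terminals arrive with the query, and there is no time to read the graph. We use the cut-covering theorem of Kratsch and Wahlstr\"om~\cite{KW20} as a black box during the preprocessing.

\paragraph{Unbreakable decompositions.}
Optimal unbreakable decompositions can be computed in $K^{O(K^2)}n+O(m)$ time \cite{Kor25}. Our construction uses the refinement step of Bellenbaum and Diestel~\cite{BD02} with the potential function of Cygan et al.~\cite{CKL21}. Lokshtanov, Saurabh and Surianarayanan~\cite{LSS20} obtained a polynomial-time construction of this kind for edge cuts, by trading off the unbreakability parameter.

\paragraph{Local flows.}
Making a flow computation local by giving every vertex a small sink capacity is an idea from local clustering \cite{OZ14}. The uncrossing that we combine it with is the one behind the isolating cuts lemma \cite{LP20}.

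\paragraph{Global queries and edge failures.}
Part (3) of Corollary~\ref{cor:variants} is restricted to edge failures for a reason. After vertex failures, even deciding whether $G\setminus F$ is connected is subject to conditional lower bounds, and the known query times are exponential in $|F|$ \cite{LS22,JPP,Kos25}. If only edges fail and $k=1$, the space can be reduced below $\ds n$ \cite{PT26}. Our claim of optimality therefore concerns oracles that support vertex failures.

\subsection{Organization}

Section~\ref{sec:framework} introduces summaries and the tools for building them, and derives the other results from Theorem~\ref{thm:summary}. Section~\ref{sec:oracle} describes the summary that the oracle returns and proves it correct. Section~\ref{sec:efficient} gives the algorithms and the bounds on time and space.

\section{The framework of cut summaries}\label{sec:framework}

\subsection{Basic definitions and notation}

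For a vertex set $U$ of a graph $J$, let $N_J(U)$ be the set of vertices outside $U$ that have a neighbour in $U$. A \emph{signing} of $J$ is a map $\chi:V(J)\to\{+,0,-\}$ such that no edge joins a vertex of sign $+$ to a vertex of sign $-$. Its set of \emph{zeros} is $Z(\chi)=\chi^{-1}(0)$, and its \emph{order} is $|Z(\chi)|$. Thus a signing is a vertex cut together with a choice of side for each component of $J\setminus Z(\chi)$. A \emph{$K$-signing} is a signing of order at most $K$.

\begin{definition}\label{def:summary}
A graph $H$ with $T\subseteq V(H)\subseteq V(G)$ is a \emph{$K$-summary} of $G$ for $T$ if:
\begin{enumerate}[label=(S\arabic*),nosep]
\item for every $K$-signing of $G$, some signing of $H$ agrees with it on $T$ and has no larger order;
\item every $K$-signing of $H$ extends to a signing of $G$ with the same zeros.
\end{enumerate}
\end{definition}

We call the vertices of $T$ \emph{terminals}. Note that $H$ need not be a subgraph of $G$.

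\subsection{Torsos and covering sets}

For $W\subseteq V(J)$, the \emph{torso} $J\langle W\rangle$ is the graph on $W$ in which two vertices are adjacent if $J$ has a path between them with no internal vertex in $W$.

\begin{lemma}\label{lem:torso}
\begin{enumerate}[label=(\arabic*),nosep]
\item If $\chi$ is a signing of $J$ with $Z(\chi)\subseteq W$, then any two nonzero vertices that are adjacent in $J\langle W\rangle$ lie in the same component of $J\setminus Z(\chi)$. In particular, $\chi$ restricts to a signing of $J\langle W\rangle$.
\item Every signing of $J\langle W\rangle$ extends to a signing of $J$ without new zeros.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), the path that gives rise to the edge contains no zero. For (2), the neighbours of a component of $J\setminus W$ form a clique of the torso, so at most one nonzero sign occurs among them. Give that sign to the component, or $+$ if none occurs.
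\end{proof}

Let $B\subseteq V(J)$. A set $W\supseteq B$ is a \emph{covering set} for $B$ in $J$ if, for every $K$-signing of $J$, there is a signing that agrees with it on $B$, has no larger order, and has all its zeros in $W$.

We use the following theorem. In it, an $(A_1,A_2)$-cut is a vertex set that meets every path from $A_1$ to $A_2$; it may intersect $A_1\cup A_2$.

\begin{theorem}[Kratsch and Wahlstr\"om \cite{KW20}]\label{thm:kw}
Given a graph with $N$ vertices and a vertex set $Q$, one can find in randomized polynomial time, with failure probability $O(2^{-N})$, a set of $O(|Q|^3)$ vertices that contains a minimum $(A_1,A_2)$-cut for all $A_1,A_2\subseteq Q$.
\end{theorem}

\begin{lemma}\label{lem:cover}
There is an integer $g=O(K^6)$, with $g\geq 2K$, such that every set $B$ of at most $2K$ vertices of a graph $J$ has a covering set of size at most $g$. Such a set can be found in randomized polynomial time, or deterministically in $2^{O(K)}|V(J)|^{O(1)}$ time.
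\end{lemma}
\begin{proof}
Replace every vertex of $B$ by $K+1$ copies with the same neighbours, and apply Theorem~\ref{thm:kw} to the set $Q$ of all copies. Let $W$ consist of $B$ and the returned vertices outside $Q$.

Let $\chi$ be a $K$-signing of $J$ with $z$ zeros outside $B$. Let $A_1$ (resp.\ $A_2$) be the set of copies of the vertices of $B$ with sign $+$ or $0$ (resp.\ $-$ or $0$). The returned set contains a minimum $(A_1,A_2)$-cut $C$. This cut consists of $A_1\cap A_2$ and at most $z\leq K$ further vertices. Hence every nonzero vertex of $B$ has a copy outside $C$. A path through one copy can be rerouted through another, so by minimality $C$ contains no copy of such a vertex. Therefore $(C\setminus Q)\cup(Z(\chi)\cap B)$ is a subset of $W$ that separates, in $J$, the positive from the negative vertices of $B$. This gives the required signing.

For the deterministic version, start with $W=V(J)$ and discard vertices outside $B$ as long as $W$ remains a covering set. Each test takes $O(3^{|B|})$ minimum cut computations. By Lemma~\ref{lem:torso}, a covering set in $J\langle W\rangle$ is also one in $J$. The final $W$ is minimal, so the first part, applied to $J\langle W\rangle$, shows that $|W|\leq g$.
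\end{proof}

We will make polynomially many calls to Lemma~\ref{lem:cover}. By padding the graphs with isolated vertices, we make the total failure probability at most $2^{-n}$. No other step is randomized.

\subsection{A hierarchy of regions}

Let $q=K^2(K+1)(2K^2+1)$. The next proposition is proved in Section~\ref{sec:hier}.

\begin{proposition}\label{prop:hier}
In polynomial time we can compute a rooted tree $\cT$ and, for every node $t$, a \emph{region} $D_t\subseteq V(G)$ and a \emph{bag} $X_t\subseteq V(G)$, with the following properties. Here $\sigma_t=N_G(D_t)$ is the \emph{interface} of $t$.
\begin{enumerate}[label=(H\arabic*),nosep]
\item The region of the root is $V(G)$. Every $G[D_t]$ is connected, and $|\sigma_t|\leq K$.
\item $\sigma_t\subsetneq X_t\subseteq\sigma_t\cup D_t$, and the regions of the children of $t$ are the components of $G[D_t\setminus X_t]$.
\item For every set $Z$ of at most $K$ vertices, at most one component of $G\setminus Z$ contains more than $q$ vertices of $X_t$.
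\end{enumerate}
\end{proposition}

We say that $t$ \emph{owns} the vertices of $X_t\cap D_t$. Every vertex has exactly one owner, and every node owns a vertex, so $\cT$ has at most $n$ nodes. Let $G_t$ be the graph on $D_t\cup\sigma_t$ formed by the edges with an end in $D_t$, and let $E_t$ be the set of those edges of $G_t$ with both ends in $X_t$. The sets $E_t$ partition $E(G)$. Every child $c$ of $t$ has $\sigma_c\subseteq X_t$, and
\begin{equation}\label{eq:split}
G_t=(X_t,E_t)\cup\bigcup_{c\text{ child of }t}G_c .
\end{equation}

\subsection{Answering the queries with a summary}

\begin{proof}[Proof of Theorem~\ref{thm:main} from Theorem~\ref{thm:summary}]
We may assume $K\geq2$. Nagamochi and Ibaraki~\cite{NI92} compute a spanning subgraph $G'$, which is a union of $K$ forests, such that the ends of every edge outside $G'$ are joined by $K$ internally disjoint paths in $G'$. Thus $G$ and $G'$ have the same components after the removal of any set of fewer than $K$ vertices and edges. By Menger's theorem, $\kappa_{G\setminus F}(x,y)$ is the minimum number of vertices and edges that separate $x$ and $y$ in $G\setminus F$. So we may work in $G'$ and ignore the failed edges outside it. We root the forests and store with every vertex its parent edges, which lets us look up an edge in $O(K)$ time.

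Let $\widehat G$ be $G'$ with every edge subdivided, so that $F$ becomes a set of vertices. This graph has size $O(\min\{m,Kn\})$, and we apply Theorem~\ref{thm:summary} to it. On a query, we obtain a summary $H$ for $T=F\cup\{x,y\}$. The minimum order of a signing of $\widehat G$ with $x\mapsto+$, $y\mapsto-$ and $F\mapsto0$ is $|F|+\kappa_{G'\setminus F}(x,y)$. By (S1) and (S2), this minimum is the same in $H$ whenever it is at most $K$ in either graph. So we look for a minimum $x$--$y$ vertex separator in $H\setminus F$, using at most $k$ augmenting paths, and we answer $k$ if there is none of size less than $k$. By (S2), the separator that we find is valid in $\widehat G$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:all}]
Build the oracle of Theorem~\ref{thm:main} with $\ds=k=2^i$ for every $2^i\leq2(n+m)$. Query these oracles in increasing order, starting with the first that has $2^i\geq|F|$, until the answer is less than $2^i$.
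\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:variants}]
For (1), add the ends of the new edges to $T$, and add the new edges, subdivided, to $H$. They are attached only to terminals, so (S1) and (S2) apply as before.

For (2), replace every original vertex of $\widehat G$ by $k$ copies with the same neighbours, and use Theorem~\ref{thm:summary} with parameter $k(\ds+2)$. All copies of $x$, of $y$ and of the failed vertices become terminals. Fewer than $k$ further zeros cannot remove all copies of a vertex, so a minimum separator of that size consists of edges of $G'$.

For (3), a minimum set that disconnects $G\setminus F$ either disconnects $G$ or separates the ends of an edge of $F$. So the answer is the minimum of the connectivity of $G$, which we store, and of the answers for the edges of $F$.
\end{proof}

\section{Designing the oracle}\label{sec:oracle}

We fix the hierarchy of Proposition~\ref{prop:hier} and the following parameters, all polynomial in $K$:
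\[
\Lambda=(K+1)(q+K^2)^2,\qquad b=g+g^2+K\Lambda,\qquad \mu=q+q\Lambda b,\qquad p=g^2 .
\]

\subsection{Small and large nodes}

We assign weights to the nodes from the bottom up. Let $w'(t)$ be the number of vertices owned by $t$ plus the sum of the weights $w(c)$ of its children. If $w'(t)\leq b$, then $t$ is \emph{small} and $w(t)=w'(t)$. Otherwise $t$ is \emph{large} and $w(t)=g$. Thus $1\leq w(t)\leq b$ for all $t$.

For a large node, let $W_t$ be a covering set for $\sigma_t$ in $G_t$ given by Lemma~\ref{lem:cover}. For a small node, let $W_t$ be the union of $X_t$ and the sets $W_c$ of its children. The \emph{gadget} of $t$ is the torso $P_t=G_t\langle W_t\rangle$.

\begin{lemma}\label{lem:gadget}
There are at most $n/(b-g)$ large nodes. For every node $t$, the set $W_t$ is a covering set for $\sigma_t$ in $G_t$, and $|W_t\setminus\sigma_t|\leq w(t)$. If $t$ is small, then $P_t$ is the union of $(X_t,E_t)$ and the gadgets of its children.
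\end{lemma}
\begin{proof}
The weight of the root is $n-\sum_{t\text{ large}}(w'(t)-g)$, which is positive. This gives the first claim.

The second claim holds by definition for large nodes, and we prove it for a small node $t$ by induction. Given a $K$-signing of $G_t$, we change it on each child region $D_c$ in turn so that its zeros there lie in $W_c$. This changes no sign on $X_t$ and does not increase the order. The size bound follows from the definition of $w(t)$.

Finally, by \eqref{eq:split}, a path of $G_t$ with no internal vertex in $X_t$ is an edge of $E_t$ or lies in a single $G_c$. This gives the last claim.
\end{proof}

\subsection{Light and heavy vertices}

Let $t$ be a large node. Many of its children may have nearly the same interface, and we first discard most of these. We scan the children in any order. A child $c$ is \emph{kept} if some pair of vertices of $\sigma_c$ lies in the interfaces of at most $K$ children kept so far, and we then \emph{charge} $c$ to one such pair. Otherwise $c$ is \emph{dropped}. Every pair is charged at most $K+1$ times. Every pair in the interface of a dropped child lies in the interfaces of at least $K+1$ kept children.

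An \emph{item} of a vertex $v\in X_t$ is an edge of $E_t$ at $v$, or a kept child $c$ with $v\in\sigma_c$. We call $v$ \emph{heavy at $t$} if it has more than $\Lambda$ items. All other vertices, including those outside $X_t$, are \emph{light at $t$}.

\begin{lemma}\label{lem:light}
Let $|Z|\leq K$, and let $C$ be a component of $G\setminus Z$ with at most $q$ vertices in $X_t$. Then every vertex of $C$ is light at $t$.
\end{lemma}
\begin{proof}
Let $v\in C\cap X_t$. Let $Y\subseteq X_t$ consist of $v$, its neighbours through $E_t$, and the interfaces $\sigma_c$ of all children with $v\in\sigma_c$. Regions are connected, so every vertex of $Y$ lies in $C$, or in $Z$, or in the interface of a child whose region meets $Z$. Hence $|Y|\leq q+K^2$. Every kept child that is an item of $v$ is charged to a pair in $Y$. So $v$ has at most $|Y|+(K+1)\binom{|Y|}{2}\leq\Lambda$ items.
\end{proof}

\subsection{Splitting the graph into parts}\label{sec:parts}

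If $s$ is a proper ancestor of $t$, we call $G_{s,t}=G_s\setminus D_t$ the \emph{zone} between $s$ and $t$. Its \emph{boundary} is $\sigma_s\cup\sigma_t$.

We \emph{mark} the nodes of $\cT$ whose depth has a fixed residue modulo $p$, chosen so that at most $n/p$ nodes are marked. The marked nodes form a forest under the ancestor relation, and we take a centroid decomposition of it. For every marked node $r$, and each of its $O(\log n)$ centroid ancestors that is a proper ancestor or descendant of $r$ in $\cT$, we call the zone between the two nodes \emph{stored}. Now let $s$ and $t$ be marked, with $s$ a proper ancestor of $t$. Their nearest common centroid ancestor lies on the path between them, so $G_{s,t}$ is the union of at most two consecutive stored zones.

Let $T$ be the query. Let $\cS$ be the subtree of $\cT$ formed by the owners of the terminals and all their ancestors. A node of $\cS$ is \emph{special} if it is the root, owns a terminal, or has at least two children in $\cS$. There are at most $2|T|$ special nodes, and the other nodes of $\cS$ form at most $2|T|$ vertical paths. Suppose that such a path has at least two marked nodes, the highest being $s$ and the lowest $t$. Then we \emph{skip} the nodes from $s$ down to the parent of $t$, and we use instead the one or two stored zones that make up $G_{s,t}$. The nodes of $\cS$ that are not skipped are \emph{active}. There are $O(|T|p)$ of them.

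For an active node $t$, we define a graph $L_t$ and its \emph{boundary} $T_t$ by
\[
L_t=(X_t,E_t)\cup\bigcup_{c\notin\cS}G_c,\qquad
T_t=\sigma_t\cup(T\cap X_t)\cup\bigcup_{c\in\cS}\sigma_c ,
\]
where $c$ ranges over the children of $t$. Note that $T_t\subseteq X_t$ and $|T_t|=O(K|T|)$.

The \emph{parts} of the query are the graphs $L_t$ and the stored zones that we use. They arise by splitting $G$ from the root downwards, by \eqref{eq:split} and by $G_s=G_{s,t}\cup G_t$. Each split is along interfaces, and these belong to the boundaries on both sides. Moreover, a skipped node owns no terminal, and the region of a node outside $\cS$ contains none. We conclude:
\begin{quote}
$(*)$ The union of the parts is $G$. A vertex of a part that is not on its boundary is not a terminal and belongs to no other part.
\end{quote}

We replace every part by a small graph that contains its boundary, and we let $H$ be the union of the replacements.

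\subsection{The case of a zone or a small node}

A stored zone is replaced by its torso on a covering set for its boundary, computed in advance with Lemma~\ref{lem:cover}. For a small active node $t$, the graph $L_t$ is replaced by the union of $(X_t,E_t)$ and the gadgets $P_c$ of the children $c\notin\cS$. This graph has at most $b+K$ vertices.

\subsection{The case of a large node}\label{sec:large}

Let $t$ be a large active node. In this subsection ``light'' means light at $t$. Let
\[
\Gamma=(X_t,E_t)\cup\bigcup_{c\text{ kept},\ c\notin\cS}P_c .
\]
This graph may be as large as $G$, so we can only afford to look at a small piece of it.

Let $S$ be the set of light vertices of $T_t$. Call $U\subseteq V(\Gamma)$ \emph{admissible} if it contains $S$ and consists of light vertices. For any $U\subseteq V(\Gamma)$, put
\[
f(U)=|N_\Gamma(U)\setminus T_t| .
\]
The function $f$ is submodular, because it is the coverage function $|(U\cup N_\Gamma(U))\setminus T_t|$ minus the modular function $|U\setminus T_t|$. Let $h=\mu|T_t|+1$, and let $U$ be an admissible set that minimizes
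\begin{equation}\label{eq:obj}
h\cdot f(U)+|U| .
\end{equation}
We replace $L_t$ by the graph $H_t$ on the vertex set $U\cup N_\Gamma(U)\cup T_t$ that has
\begin{itemize}[nosep]
\item all edges of $\Gamma$ with an end in $U$, and
\item a clique on the vertices of $H_t$ outside $U$.
\end{itemize}

\begin{lemma}\label{lem:kernel}
Let $\chi$ be a $K$-signing of $G$ whose zeros in $D_c$ lie in $W_c$, for every child $c\notin\cS$ of $t$. Then $H_t$ has a signing that agrees with $\chi$ on $T_t$, and whose number of zeros outside $T_t$ is at most that of $\chi$ in $V(L_t)\setminus T_t$.
\end{lemma}

\begin{remark}
The clique forces everything outside $U$ onto one side, so we must move the other side of $\chi$ into $U$. If $U$ minimized $f$ alone, this would be ordinary uncrossing, but $U$ could be huge. The term $|U|$ keeps it small. By (H3) the side to be moved has fewer than $h$ vertices, so this term is too weak to affect the integer $f$.
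\end{remark}

\begin{proof}
Let $Z=Z(\chi)$. By (H3) and symmetry, we may assume that every component of $G\setminus Z$ with sign $-$ has at most $q$ vertices in $X_t$. By Lemma~\ref{lem:torso}(1), $\chi$ restricts to a signing of $\Gamma$, and every component of $\Gamma\setminus Z$ lies within a component of $G\setminus Z$.

Let $M$ be the union of the components of $\Gamma\setminus Z$ that have sign $-$ and meet $T_t$. Each of them has at most $q$ vertices in $X_t$, and by Lemma~\ref{lem:light} all its vertices are light. Its other vertices belong to gadgets that are items of those at most $q$ vertices. So it has at most $q+q\Lambda b=\mu$ vertices, and therefore $|M|<h$.

The set $M\cup U$ is admissible. By the choice of $U$,
\[
h\cdot f(M\cup U)\ \geq\ h\cdot f(U)+|U|-|M\cup U|\ >\ h\cdot f(U)-h .
\]
Since $f$ is integral, $f(M\cup U)\geq f(U)$. Submodularity now gives $f(M\cap U)\leq f(M)$.

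Define $\psi$ on $V(H_t)$ to be $-$ on $M\cap U$, to be $0$ on $N_\Gamma(M\cap U)\cup(Z\cap T_t)$, and to be $+$ elsewhere. A vertex of $U$ has the same neighbours in $H_t$ as in $\Gamma$, so $\psi$ is a signing of $H_t$.

We check that $\psi$ agrees with $\chi$ on $T_t$. A vertex of $T_t$ with $\chi=-$ lies in $M$. It is thus light, so it lies in $S\subseteq U$, and it has $\psi=-$. A vertex of $T_t$ with $\chi=0$ has $\psi=0$ by definition. A vertex of $T_t$ with $\chi=+$ lies outside $M\cup Z$, and $N_\Gamma(M\cap U)\subseteq M\cup N_\Gamma(M)\subseteq M\cup Z$. So it has $\psi=+$.

Finally, $\psi$ has $f(M\cap U)\leq f(M)$ zeros outside $T_t$. The $f(M)$ vertices of $N_\Gamma(M)\setminus T_t$ are zeros of $\chi$ in $V(L_t)\setminus T_t$.
\end{proof}

\subsection{Correctness of the summary}

\begin{proposition}\label{prop:correct}
The graph $H$ is a $K$-summary of $G$ for $T$.
\end{proposition}
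\begin{proof}
Every terminal lies on the boundary of the part of its owner, so $T\subseteq V(H)$.

\emph{Property (S1).} Let $\chi$ be a $K$-signing of $G$. We first modify it inside every zone that is a part, and inside $D_c$ for every child $c\notin\cS$ of an active node, so that the zeros there lie in the corresponding covering sets. By $(*)$ these changes are independent of each other. They do not increase the order, and they change no sign on the boundary of a part.

By Lemma~\ref{lem:torso}(1), the new signing restricts to a signing of the replacement of every zone and of every small active node. For the large active nodes we take the signings of Lemma~\ref{lem:kernel}. All these signings agree with $\chi$ on the boundaries, so together they form a signing of $H$ that agrees with $\chi$ on $T$. The number of zeros off the boundary has not increased in any part, so by $(*)$ neither has the order.

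\emph{Property (S2).} Let $\psi$ be a $K$-signing of $H$. We extend it part by part, without ever adding a zero. For zones and small active nodes we use Lemma~\ref{lem:torso}(2).

Let $t$ be a large active node. At most one nonzero sign occurs on the clique $V(H_t)\setminus U$. Give this sign, or $+$ if none occurs, to all vertices of $\Gamma$ outside $H_t$. Every edge of $\Gamma$ that is missing from $H_t$ has both ends outside $U$, so we obtain a signing of $\Gamma$. By Lemma~\ref{lem:torso}(2), it extends to $G_c$ for every kept child $c\notin\cS$.

It remains to sign $D_c$ for the dropped children $c\notin\cS$ of the large active nodes. We treat these nodes from the bottom up. When we reach $t$, we thus have a signing of all of $G_{c'}$ for every kept child $c'$ of $t$. Let $c$ be dropped, and let $u,v\in\sigma_c$ be distinct. There are $K+1$ kept children whose interfaces contain $u$ and $v$. Their regions are disjoint, so one of them contains no zero. That region is connected and adjacent to both $u$ and $v$, so $u$ and $v$ do not have opposite signs. Hence at most one nonzero sign occurs on $\sigma_c$. We give that sign, or $+$ if none occurs, to all of $D_c$.
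\end{proof}

\section{Efficient computation}\label{sec:efficient}

\subsection{Computing the hierarchy}\label{sec:hier}

We first show how to detect a violation of (H3) in polynomial time.

\begin{lemma}\label{lem:seeds}
Let $X\subseteq V(G)$ be such that every component of $G\setminus X$ has at most $K$ neighbours. In polynomial time we can either confirm that $X$ has property (H3), or find disjoint sets $Y_1,Y_2\subseteq X$, of size $K+1$ each, that have a $(Y_1,Y_2)$-cut of size at most $K$.
\end{lemma}
\begin{proof}
Let $R=G\langle X\rangle$, and call a vertex \emph{high} if its degree in $R$ exceeds $2K^2$. From a high vertex $v$ there are $2K+1$ paths of $G$ to other vertices of $X$ that pairwise share only $v$. Indeed, pick an $R$-neighbour of $v$ and a path to it, which is an edge or runs through a component $D$ of $G\setminus X$. Then exclude this neighbour, and all of $N_G(D)$ in the second case, and repeat. Each step excludes at most $K$ neighbours.

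Remove the high vertices from $R$. We partition every remaining component with more than $K$ vertices into connected \emph{pieces}, each with at least $K+1$ and at most $(K+1)(2K^2+1)$ vertices. To do so, take a rooted spanning tree, and repeatedly cut off a deepest subtree with more than $K$ vertices. Such a subtree has at most $1+2K^3$ vertices. At most $K$ vertices are left at the end, and we add them to an adjacent piece.

A \emph{seed} is a piece or a single high vertex. For every two seeds, we test with a maximum flow whether some set $Z$ of at most $K$ vertices, disjoint from both, separates them in $G$. Suppose so. For each of the two seeds, the components of $G\setminus Z$ that meet it contain at least $K+1$ vertices of $X$. This is clear for a piece, and for a high vertex $K+1$ of its paths avoid $Z$. This gives $Y_1$ and $Y_2$.

If all tests fail, we claim that (H3) holds. It suffices to show that, for $|Z|\leq K$, every component $C$ of $G\setminus Z$ with more than $q$ vertices of $X$ contains a seed. Suppose that $C$ contains no high vertex. The set $C\cap X$ is connected in $R$ and has more than $K$ vertices, so each of its vertices lies in a piece. Let $Z^*$ consist of $Z\cap X$ and the neighbours of those components of $G\setminus X$ that meet $Z$. Then $|Z^*|\leq K^2$, so the pieces that meet $Z^*$ contain at most $q$ vertices in total. Hence $C$ meets a piece that avoids $Z^*$. Every edge of $R$ within that piece comes from a path of $G$ that avoids $Z$, so the whole piece lies in $C$.
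\end{proof}

Recall that a \emph{tree decomposition} of $G$ assigns a bag $\beta(t)\subseteq V(G)$ to every node of a tree, so that every edge lies within a bag and the nodes containing any given vertex form a nonempty subtree. An \emph{adhesion} is the intersection of two adjacent bags. The next lemma is the refinement step of \cite{BD02,CKL21}, and we include its proof for completeness. Let
\[
\Phi=\sum_t\max\{0,\,|\beta(t)|-(2K+1)\}.
\]

\begin{lemma}\label{lem:refine}
Consider a tree decomposition with adhesions of size at most $K$, and sets $Y_1,Y_2$ as in Lemma~\ref{lem:seeds} that are contained in a bag $\beta(s)$. In polynomial time we can compute a tree decomposition with at most $n$ nodes, adhesions of size at most $K$, and smaller $\Phi$.
\end{lemma}
\begin{proof}
Let $Z$ be a minimum $(Y_1,Y_2)$-cut. Write $V(G)=A_1\cup A_2$, where $Y_i\subseteq A_i$, $A_1\cap A_2=Z$, and no edge joins $A_1\setminus Z$ to $A_2\setminus Z$. By Menger's theorem, for each $i$ there are disjoint paths, one from every $z\in Z$ to $Y_i$, that lie in $A_i\setminus Z$ apart from their first vertex.

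Root the tree at $s$. Let $Z_t$ be the set of vertices of $Z\setminus\beta(t)$ that occur in a bag below $t$, and put $\beta_i(t)=(\beta(t)\cap A_i)\cup Z_t$. Then $\beta_i$ is a tree decomposition of $G[A_i]$ whose root bag contains $Z$. Joining the roots of the two copies of the tree gives a tree decomposition of $G$, in which the new adhesion is $Z$.

For $z\in Z_t$, the path from $z$ to $Y_{3-i}\subseteq\beta(s)$ meets $\beta(t)$ in a vertex outside $A_i$. These vertices are distinct, so $|\beta_i(t)|\leq|\beta(t)|$. Next, let $\sigma$ be the adhesion between $t$ and its parent. In the $i$-th copy it is replaced by $\sigma\cap A_i$ together with the vertices of $Z\setminus\sigma$ that occur in the subtree of $t$. The paths from the latter to $Y_{3-i}$ meet $\sigma$ in distinct vertices outside $A_i$, so the adhesion does not grow.

We also have $|\beta_1(t)|+|\beta_2(t)|\leq|\beta(t)|+2K$. So if both new bags have more than $2K+1$ vertices, their total contribution to $\Phi$ is strictly less than that of $\beta(t)$. Otherwise at most one of them contributes, and it contributes no more than $\beta(t)$. For the root, $|\beta(s)|>2K+1$ and
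\[
|\beta_i(s)|=|\beta(s)\setminus A_{3-i}|+|Z|\leq|\beta(s)|-(K+1)+K<|\beta(s)| ,
\]
so its contribution decreases in either case. Thus $\Phi$ decreases.

Finally, as long as a bag is contained in an adjacent one, we contract the edge between them. This increases neither $\Phi$ nor the adhesions, and it leaves at most $n$ nodes.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hier}]
Start with the single bag $V(G)$, for which $\Phi\leq n$. The neighbours of a component of $G\setminus\beta(t)$ lie in an adhesion, so Lemma~\ref{lem:seeds} applies to every bag. After at most $n$ applications of Lemma~\ref{lem:refine}, all bags have property (H3), and therefore so do all their subsets.

Root this decomposition. We build $\cT$ from the top, giving its root the region $V(G)$ and the root bag. We maintain that every further region $D$ is a component of $G\setminus\beta(s)$ whose vertices occur only below some node $s$. Since $D$ is connected, there is a unique highest node $s'$ whose bag meets $D$. Every vertex of $N_G(D)$ lies in $\beta(s)$ and in a bag of the subtree of $s'$. Hence $N_G(D)$ is contained in the adhesion between $s'$ and its parent, and $|N_G(D)|\leq K$. We give $D$ the bag $N_G(D)\cup(D\cap\beta(s'))$, which is a subset of $\beta(s')$. The components of $G[D\setminus\beta(s')]$ are components of $G\setminus\beta(s')$ that occur only below $s'$, and they become the regions of the children.
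\end{proof}

\subsection{Computing the set $U$}\label{sec:flow}

We use the notation of Section~\ref{sec:large}. Every light vertex has degree at most $\delta=\Lambda(b+K)$ in $\Gamma$.

\begin{lemma}\label{lem:flow}
Suppose that in $(K+|T|)^{O(1)}$ time we can test whether a vertex of $\Gamma$ is light and, if it is, list its neighbours. Then we can compute $U$ and $H_t$ in $(K+|T|)^{O(1)}$ time.
\end{lemma}
\begin{proof}
Consider the network with a source, a sink, and two nodes $v^{\mathrm{in}},v^{\mathrm{out}}$ for every $v\in V(\Gamma)\setminus T_t$. Its arcs are:
\begin{itemize}[nosep]
\item from the source to $v^{\mathrm{in}}$, with infinite capacity, for $v\in N_\Gamma(S)$;
\item from $v^{\mathrm{in}}$ to $v^{\mathrm{out}}$, with capacity $h$;
\item from $v^{\mathrm{out}}$ to the sink, with capacity $1$ if $v$ is light and infinite capacity otherwise;
\item from $v^{\mathrm{out}}$ to $u^{\mathrm{in}}$, with infinite capacity, if $v$ is light and $u$ is a neighbour of $v$.
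\end{itemize}

Given a finite cut, let $U'$ consist of $S$ and the vertices $v$ with $v^{\mathrm{out}}$ on the source side. Then $U'$ is admissible, and the capacity of the cut is at least $h\cdot f(U')+|U'|-|S|$. Conversely, every admissible $U'$ gives a cut of exactly this capacity. Its source side has both nodes of every $v\in U'\setminus S$, and $v^{\mathrm{in}}$ for every $v\in N_\Gamma(U')\setminus T_t$. So a minimum cut yields a minimizer of \eqref{eq:obj}. The maximum flow value is at most $h\cdot f(S)\leq\varphi$, where $\varphi=h|T_t|\delta$.

We find a maximum flow by unit augmentations, storing only the arcs that carry flow. Call $v^{\mathrm{out}}$ \emph{full} if its arc to the sink is saturated. There are at most $\varphi$ full nodes at any time, and all belong to light vertices. A search of the residual network stops as soon as it reaches a node $v^{\mathrm{out}}$ that is not full. It therefore lists the neighbours of at most $\varphi$ light vertices besides those in $S$, and every node $u^{\mathrm{in}}$ that it visits belongs to one of these vertices or to a neighbour. The residual arcs out of $u^{\mathrm{in}}$ lead to $u^{\mathrm{out}}$ or reverse a stored arc. So each of the at most $\varphi+1$ searches takes $(K+|T|)^{O(1)}$ time.

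The last search yields a minimum cut, and hence $U$. We have $|U|\leq\varphi+|S|$, and we build $H_t$ from the neighbour lists of $U$.
\end{proof}

\subsection{Space usage and query time}

\begin{proof}[Proof of Theorem~\ref{thm:summary}]
The data structure consists of the following.
\begin{enumerate}[label=(\arabic*)]
\item The tree $\cT$ and the centroid decomposition, with constant-time structures for nearest common ancestors and level ancestors \cite{BF00,BF04}. We also store the owner of every vertex and, for every node $t$, the vertices it owns and the set $E_t$. This takes $O(n+m)$ words.
\item For every light vertex $v$ owned by a large node, the list of its items at that node. Distinct items account for distinct edges at $v$, so this takes $O(m)$ words.
\item For every large node $t$, the gadget $P_t$, the set $\sigma_t$, and the items of the vertices of $\sigma_t$ that are light at $t$. This is $O(g^2+K\Lambda)=O(b-g)$ words per large node, and so $O(n)$ words in total by Lemma~\ref{lem:gadget}.
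\item For every stored zone, the adjacency matrix of its replacement. The boundary vertices come first, in sorted order, and no vertex names are stored. A matrix takes $O(g^2)$ \emph{bits}. So the $O(\log n)$ matrices of a marked node fit in $O(g^2)$ words, in an array indexed by the level of the centroid. There are at most $n/g^2$ marked nodes, so this takes $O(n)$ words.
\end{enumerate}
All of this is computed in polynomial time by Proposition~\ref{prop:hier} and Lemma~\ref{lem:cover}.

We can produce $P_t$ and $\sigma_t$ for any node $t$ in $K^{O(1)}$ time. For a large node they are stored. For a small node we unfold the recursion of Lemma~\ref{lem:gadget} until we reach large nodes. This visits at most $w(t)\leq b$ nodes, because every visited node contributes at least $1$ to $w(t)$. The interface $\sigma_t$ consists of the vertices of $P_t$ whose owner is a proper ancestor of $t$.

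Given $T$, we find the special nodes by sorting the owners in preorder and taking the nearest common ancestors of consecutive ones. The active nodes, their children in $\cS$, and the stored zones are then found by level ancestor and centroid queries. The replacement of a zone is read from (4), and its boundary is recovered from the two interfaces. The replacement for a small active node is assembled from the gadgets of its at most $b$ children.

For a large active node $t$ we apply Lemma~\ref{lem:flow}. Its assumption is met by (2) and (3). The neighbours of a light vertex of $X_t$ are obtained from its items, ignoring the children in $\cS$. The neighbours of any other vertex of $\Gamma$ are obtained from the gadget of the child whose region contains it.

There are $O(|T|p)$ parts, so $H$ is built in $(K+|T|)^{O(1)}$ time. By Proposition~\ref{prop:correct}, it is a $K$-summary.

The only anonymous vertices of $H$ are those inside the zones. To report them, we keep a second copy of the marks and of (4), with $p=g^2\lceil\log_2 n\rceil$ and with vertex names. This copy also takes $O(n)$ words. The number of parts grows by a factor of $O(\log n)$, and each part is handled in the same time as before. Their union is formed in linear time with an array indexed by the vertices.
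\end{proof}

\begin{thebibliography}{99}\small

\bibitem{BD02} P.~Bellenbaum and R.~Diestel. Two short proofs concerning tree-decompositions. \emph{Combin. Probab. Comput.} 11(6), 2002.

\bibitem{BF00} M.~A.~Bender and M.~Farach-Colton. The LCA problem revisited. In \emph{LATIN}, 2000.

\bibitem{BF04} M.~A.~Bender and M.~Farach-Colton. The level ancestor problem simplified. \emph{Theor. Comput. Sci.} 321(1), 2004.

\bibitem{BFSW26} S.~Bhattacharya, E.~Farokhnejad, T.~Saranurak, and H.~Wang. Connectivity oracles under vertex failures via a simple and fast low-degree Steiner forest decomposition. arXiv:2609.02388, 2026.

\bibitem{BS19} J.~van den Brand and T.~Saranurak. Sensitive distance and reachability oracles for large batch updates. In \emph{FOCS}, 2019.

\bibitem{CDK21} P.~Chalermsook, S.~Das, Y.~Kook, B.~Laekhanukit, Y.~P.~Liu, R.~Peng, M.~Sellke, and D.~Vaz. Vertex sparsification for edge connectivity. In \emph{SODA}, 2021.

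\bibitem{CLL13} H.~Y.~Cheung, L.~C.~Lau, and K.~M.~Leung. Graph connectivities, network coding, and expander graphs. \emph{SIAM J. Comput.} 42(3), 2013.

\bibitem{CKL21} M.~Cygan, P.~Komosa, D.~Lokshtanov, M.~Pilipczuk, M.~Pilipczuk, S.~Saurabh, and M.~Wahlstr\"om. Randomized contractions meet lean decompositions. \emph{ACM Trans. Algorithms} 17(1), 2021.

\bibitem{DP20} R.~Duan and S.~Pettie. Connectivity oracles for graphs subject to vertex failures. \emph{SIAM J. Comput.} 49(6), 2020.

\bibitem{JPP} Y.~Jiang, M.~Parter, and A.~Petruschka. New oracles and labeling schemes for vertex cut queries. arXiv preprint, 2025.

\bibitem{JS21} W.~Jin and X.~Sun. Fully dynamic $s$-$t$ edge connectivity in subpolynomial time. In \emph{FOCS}, 2021.

\bibitem{Kor25} T.~Korhonen. Linear-time algorithms for $k$-edge-connected components, $k$-lean tree decompositions, and more. In \emph{STOC}, 2025. arXiv:2411.02658.

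\bibitem{Kos23} E.~Kosinas. Connectivity queries under vertex failures: not optimal, but practical. In \emph{ESA}, 2023.

\bibitem{Kos25} E.~Kosinas. An optimal $3$-fault-tolerant connectivity oracle. arXiv:2504.17937, 2025.

\bibitem{KW20} S.~Kratsch and M.~Wahlstr\"om. Representative sets and irrelevant vertices: new tools for kernelization. \emph{J. ACM} 67(3), 2020.

\bibitem{LP20} J.~Li and D.~Panigrahi. Deterministic min-cut in poly-logarithmic max-flows. In \emph{FOCS}, 2020.

\bibitem{LLPSW26} X.~Li, Y.~Long, D.~Pidugu, T.~Saranurak, and B.~Wang. Connectivity oracle under vertex failures by shortcutting unbreakable decomposition. arXiv:2605.07168, 2026.

\bibitem{Liu23} Y.~P.~Liu. Vertex sparsification for edge connectivity in polynomial time. In \emph{ITCS}, 2023.

\bibitem{LSS20} D.~Lokshtanov, S.~Saurabh, and V.~Surianarayanan. A parameterized approximation scheme for Min $k$-Cut. In \emph{FOCS}, 2020.

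\bibitem{LS22} Y.~Long and T.~Saranurak. Near-optimal deterministic vertex-failure connectivity oracles. In \emph{FOCS}, 2022.

\bibitem{LW24} Y.~Long and Y.~Wang. Better decremental and fully dynamic sensitivity oracles for subgraph connectivity. In \emph{ICALP}, 2024.

\bibitem{NI92} H.~Nagamochi and T.~Ibaraki. A linear-time algorithm for finding a sparse $k$-connected spanning subgraph of a $k$-connected graph. \emph{Algorithmica} 7, 1992.

\bibitem{Nut22} Z.~Nutov. Data structures for node connectivity queries. In \emph{ESA}, 2022.

\bibitem{OZ14} L.~Orecchia and Z.~A.~Zhu. Flow-based algorithms for local graph clustering. In \emph{SODA}, 2014.

\bibitem{PT26} M.~Parter and E.~Tzalik. Deterministic fault-tolerant connectivity oracles with subquadratic space. arXiv:2611.06857, 2026.

\bibitem{PSY22} S.~Pettie, T.~Saranurak, and L.~Yin. Optimal vertex connectivity oracles. In \emph{STOC}, 2022.

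\bibitem{PSSTV22} M.~Pilipczuk, N.~Schirrmacher, S.~Siebertz, S.~Toru\'nczyk, and A.~Vigny. Algorithms and data structures for first-order logic with connectivity under vertex failures. In \emph{ICALP}, 2022.

\bibitem{SY22} T.~Saranurak and S.~Yingchareonthawornchai. Deterministic small vertex connectivity in almost linear time. In \emph{FOCS}, 2022.

\end{thebibliography}

\end{document}
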